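\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\zz}{\mathsf{z}}
\newcommand{\step}[1]{\medskip\noindent{\sc Step} #1.}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Quasilinear SPDEs with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the uniformly parabolic equation
\[
\partial_tu=a(u):\nabla^2u+\sigma(u)f
\]
on the $d$-dimensional torus, where $a$ is matrix-valued and $f$ is a distribution of parabolic regularity $\alpha-2$. For Gaussian $f$ and $\alpha>\frac23$, Otto and Weber constructed renormalized solutions for noise of small amplitude. We prove that the initial value problem is well-posed for all times, all amplitudes and all H\"older continuous data, with bounds that are polynomial in these quantities. In one space dimension we also remove the smallness condition on the solution from their uniqueness statement.

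The deterministic analysis covers the full subcritical range $\alpha\in(0,1)$, given bounds on a model. Its core is an interior H\"older estimate for solutions of arbitrary oscillation, which removes the smallness assumption from the a priori bound of Otto, Sauer, Smith and Weber. It is obtained by applying the Krylov--Safonov theorem above the scale on which the solution is described by the model.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns large solutions of
\begin{equation}\label{eq}
\partial_tu=a(u):\nabla^2u+\sigma(u)f
\end{equation}
for a forcing $f$ in the parabolic H\"older space $C^{\alpha-2}$, $\alpha<1$. The function $a$ takes values in the symmetric $d\times d$ matrices. We assume $a,\sigma\in C^3(\R)$ and, for some $\lambda>0$,
\begin{equation}\label{ell}
\lambda\le a\le\lambda^{-1},\qquad|\sigma|\le1,\qquad|a^{(i)}|,|\sigma^{(i)}|\le\lambda^{-1}\quad(i=1,2,3).
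\end{equation}
Since $u$ is at best of class $C^\alpha$, neither product in \eqref{eq} is classically defined, and the equation has to be renormalized. Let $\varphi$ be a Schwartz function of integral one and let $f_\eps$ be the convolution of $f$ with $\eps^{-d-2}\varphi(t/\eps^2,x/\eps)$. For a constant matrix $b$, let $v_\eps(\cdot,b)$ be the mean-free periodic solution of $(\partial_t-b:\nabla^2)v_\eps=f_\eps$. With $\langle\cdot\rangle$ denoting the expectation, the counterterm for $\alpha>\frac23$ is
\begin{equation}\label{heps}
h_\eps(k):=\sigma'(k)\sigma(k)\langle v_\eps f_\eps\rangle+\sigma^2(k)\,a'(k):\langle v_\eps\nabla^2v_\eps\rangle,\qquad v_\eps=v_\eps(\cdot,a(k)),
\end{equation}
and for a noise amplitude $\eta>0$ the renormalized equation reads
\begin{equation}\label{ren}
\partial_tu_\eps=a(u_\eps):\nabla^2u_\eps+\eta\sigma(u_\eps)f_\eps-\eta^2h_\eps(u_\eps).
\end{equation}

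Otto and Weber \cite[Theorem 1.1]{OW} treat $d=1$ and space-time periodic solutions, with the right hand side of \eqref{ren} projected onto mean-free functions. They find a deterministic $\delta>0$ and a random $\eta_0>0$, with all negative moments, such that for $\eta\le\eta_0$ there is exactly one mean-free solution with $[u_\eps]_\alpha\le\delta$, and this solution converges as $\eps\downarrow0$. The small amplitude is their substitute for a short time interval. Our aim is to dispense with both.

\medskip

For constant $a$, the corresponding question was recently settled by Esquivel and Schwarzfischer \cite{ES}. They observed that solutions with constant initial data live on a time interval which does not depend on the constant. By the comparison principle this bounds the supremum norm of every solution, and we borrow this argument. In the quasilinear case, however, a bound on the supremum norm does not by itself allow one to continue the solution. The solution theories freeze the coefficient $a(u)$, and thus need to know a scale on which $u$ oscillates little. The classical source of such a scale is the Krylov--Safonov theorem \cite{KS}, which does not tolerate a right hand side like the one in \eqref{ren}.

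We apply that theorem on scales \emph{larger} than the unknown one. Suppose that $u$ is well described by the model on a scale $\ell$. If $\ell$ is very small, the noise is weak on that scale. A mollification of $u$ then solves a linear equation in non-divergence form with small right hand side, and the counterterm has disappeared. The Krylov--Safonov theorem, used on a cylinder much larger than $\ell$, shows that the oscillation of $u$ on scale $\ell$ is tiny. By Schauder theory, the description of $u$ then persists on scale $4\ell$. This can be repeated until $\ell$ reaches a size that depends only on the model and on the overall oscillation of $u$.

To carry this out we need a local theory that includes the initial layer and differences of solutions. We give a self-contained one for all $\alpha\in(0,1)$. In the spirit of Davie's approach to rough differential equations \cite{Davie}, its input is a family of approximate local solutions, about which only estimates in the supremum norm are assumed. Combined with stochastic bounds, it gives our main result.

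\begin{theorem}\label{T1}
Let $d\ge1$ and assume \eqref{ell}. Let $f$ be a stationary, centered, space-time periodic Gaussian distribution satisfying \eqref{A} for some $\alpha'\in(\frac23,1)$. Let $\frac23<\alpha<\alpha'$ and $0<\beta\le\alpha$. There are a random variable $N$ with moments of all orders and deterministic constants $C,\mm$ such that, almost surely, the following holds for every $\eta>0$ and every $u_0\in C^\beta(\T^d)$.

The classical solutions $u_\eps$ of \eqref{ren} with $u_\eps(0,\cdot)=u_0$ satisfy, for all $\eps\in(0,1]$ and $T>0$,
\begin{align}
\|u_\eps(T,\cdot)\|&\le\|u_0\|+1+C(1+\eta N)^{2/\alpha}\,T,\label{m1}\\
[u_\eps]_{\beta,[0,T]\times\T^d}&\le C\big(1+T+\eta N+[u_0]_\beta\big)^{\mm}.\label{m2}
\end{align}
As $\eps\downarrow0$ they converge, uniformly on $[0,T]\times\T^d$ and in $C^\alpha([t,T]\times\T^d)$ for all $0<t<T<\infty$. The limit does not depend on $\varphi$. It is the only solution of class $C^\beta$ with datum $u_0$, in the sense of Definition \ref{Dsol} for the limiting model.
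\end{theorem}

The assumption \eqref{A} includes spatial white noise for $d=2$. For $d=1$ it includes the noises of \cite{OW}, except for a range of exponents in which the renormalized products have unbounded variance, see Section \ref{s:stoch}. As in \cite{OW} we take $f$ periodic in time; the deterministic theory does not use this. We make no claim on time-periodic \emph{solutions} for large $\eta$. For small $\eta$, our estimates exclude all periodic solutions other than the small one.

\begin{theorem}\label{T2}
In the setting of Theorem \ref{T1} let $d=1$. For every $\delta>0$ there is a deterministic $c>0$ such that, almost surely, for $\eta\le c/N$ and $\eps\in(0,1]$, every classical space-time periodic function $u_\eps$ which solves \eqref{ren} up to an additive constant satisfies $[u_\eps]_\alpha\le\delta$.
\end{theorem}

Hence, with $\eta_0$ replaced by $\min\{\eta_0,c/N\}$, uniqueness in \cite[Theorem 1.1]{OW} holds among all mean-free periodic solutions.

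For additive forcing and any $\alpha\in(0,1)$, Otto, Sauer, Smith and Weber \cite{OSSW} proved an interior H\"older bound for solutions whose supremum norm is below a small universal constant. Their hypothesis is a bound on a model, which is constructed in \cite{LOTT}. At the price of more derivatives of $a$, the smallness can be dropped.

\begin{theorem}\label{T3}
Let $\alpha\in(0,1)$ with $\frac2\alpha\notin\mathbb N$. Let $a\in[\lambda,\lambda^{-1}]$ be scalar, with bounded derivatives of all orders. Let $\xi$ satisfy Assumptions 1 and 2 of \cite{OSSW}, recalled in Section \ref{s:final}, with model norm $[\Pi]$ and counterterm $h$. Then every smooth solution of $\partial_tu-a(u)\Delta u+h(u)=\xi$ in the parabolic ball $B_1$ satisfies
\[
[u]_{\alpha,B_{1/4}}\le C\big(1+[\Pi]+\osc_{B_1}u\big)^{\mm},
\]
where $C$ and $\mm$ depend only on $d$, $\alpha$ and $a$.
\end{theorem}

Global well-posedness also holds for all $\alpha\in(0,1)$, given a convergent sequence of models, see Theorem \ref{Tglob} and Lemma \ref{Lgrad}. We carry out the stochastic construction of such models only for $\alpha>\frac23$.

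\medskip

We close with further related work. Short-time results for \eqref{eq} with $\alpha>\frac23$ are due to Bailleul, Debussche and Hofmanov\'a \cite{BDH} and to Furlan and Gubinelli \cite{FG}. Rougher noises are treated, again for short times, in \cite{GH,Ge,BHK}. The global results for singular quasilinear equations that we know of are one-dimensional and use special structure: Funaki and Xie \cite{FX} rely on an energy inequality, and Bruned, Gerencs\'er and Nadeem \cite{BGN} on the chain rule and It\^o calculus for space-time white noise. For constant $a$, the result of \cite{ES} was preceded by \cite{CFW,SZZ}, and Sauer and Steele \cite{SS} extended it to the generalized KPZ equation. To our knowledge, no pathwise large-data estimate was available for \eqref{eq} with general non-constant $a$.

Several of our tools are adaptations. The reconstruction argument is a version of Hairer's theorem \cite{Hairer}, in the form given in \cite{OW,MW}. Lemma \ref{LS} follows Safonov's method as used in \cite{OW}. Lemma \ref{LD} is a doubling argument of the kind found in \cite{PQS}. The maximum principle is applied to mollified solutions also in \cite{MW,CFW}.

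\section{Setup}

For $z=(t,x)\in\R\times\R^d$ we write $z_t=t$, $z_x=x$ and $|z|:=\max\{|t|^{1/2},|x|\}$. H\"older seminorms $[\cdot]_\alpha$ refer to this distance. We use the backward cylinders $Q_r(z):=[t-r^2,t]\times\bar B_r(x)$, and $\|\cdot\|_Q$ is the supremum norm on $Q$. A function is called \emph{affine} if it is affine in $x$ and independent of $t$, and $\|w\|_Q^*$ denotes the distance in $\|\cdot\|_Q$ from $w$ to the affine functions. Let $\mathfrak A$ be the set of symmetric matrices with $\lambda\le b\le\lambda^{-1}$, and $L_b:=\partial_t-b:\nabla^2$.

\medskip

Following \cite{MW}, we fix a smooth $\chi\ge0$ of integral one, even in $x$ and supported in the interior of $Q_{1/2}(0)$. With $\chi^r$ denoting its parabolic rescaling, we set
\[
\psi^r:=\chi^r*\chi^{r/2}*\chi^{r/4}*\cdots,\qquad w_r(z):=\int\psi^r(y)w(z+y)\,dy.
\]
The kernel $\psi^r$ is smooth, supported in $Q_r(0)$, and reproduces affine functions. Therefore
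\begin{gather}
w_r(z)=\int\chi^r(y)\,w_{r/2}(z+y)\,dy,\label{semi}\\
\big(|w-w_r|+r|\partial_rw_r|+r^2|\partial_tw_r|+r^2|\nabla^2w_r|\big)(z)\lesssim\|w\|^*_{Q_r(z)}.\label{moll}
\end{gather}
For periodic $f$, the expression $\|f\|_{\alpha-2}:=\sup_{r\le1}r^{2-\alpha}\|f_r\|$ is an equivalent norm on $C^{\alpha-2}$.

\medskip

We use the following classical facts, see \cite{KS,Lieb,Krylov}.

(F1) \emph{Krylov--Safonov estimate.} There is $\alpha_0=\alpha_0(d,\lambda)>0$ such that, if $|\partial_tw-b(z):\nabla^2w|\le G$ classically in $Q_R$ for a measurable $\mathfrak A$-valued $b$, then $\osc_{Q_r}w\lesssim(r/R)^{\alpha_0}(\osc_{Q_R}w+R^2G)$ for $r\le R$.

(F2) \emph{Classical solutions.} Let $a:\R\to\mathfrak A$ be Lipschitz, and let $F(z,k)$ be bounded, Lipschitz and periodic in $x$. For periodic data in $C^\beta$, $\beta\in(0,1)$, the equation
\begin{equation}\label{cl}
\partial_tu=a(u):\nabla^2u+F(z,u)
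\end{equation}
has a global periodic classical solution, of class $C^\beta$ up to the initial time. For smooth data, $\nabla^2u$ is bounded up to the initial time. If one of two solutions has bounded Hessian, their difference solves a linear parabolic equation with bounded coefficients, so that the comparison principle holds.

(F3) \emph{Schauder estimates.} For periodic $g$, let $I_bg$ be the mean-free periodic solution of $L_bw=g-\int_{\T^{1+d}}g$. Uniformly in $b\in\mathfrak A$, the operator $I_b$ maps $C^{\alpha-2}$ to $C^\alpha$ and $C^{\alpha-1}$ to $C^{\alpha+1}$. So do its $b$-derivatives, since $\partial_bI_b=I_b\nabla^2I_b$.

\medskip

In the deterministic analysis we fix
\[
\alpha\in(0,1),\qquad\gamma\in(2-\alpha,2),\qquad\kappa:=\alpha+\gamma-2>0,\qquad\beta\in(0,\alpha].
\]
Until Lemma \ref{Lmod} we only assume that $a:\R\to\mathfrak A$ and $a'$ are Lipschitz with constant $\lambda^{-1}$. The constants in $\lesssim$ and the exponents $\mm$, which may change from line to line, depend only on $d,\lambda,\alpha,\gamma,\beta$.

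\section{Deterministic Analysis}

A solution will be compared near each point $z$ with a member of a family of functions. The family is indexed by a jet $j=(k,p)\in\R\times\R^d$, where $k$ stands for the value of the solution and $p$ for a generalized gradient. On scale $r$ we use
\[
|j|_r:=|k|+r|p|,\qquad J_r:=\{j:r|p|\le1\}.
\]
The size of the noise is expressed by a length $\rho$, through $\theta(r):=(r/\rho)^\alpha$.

\begin{definition}\label{Dmod}
A \emph{model of scale $\rho$} on $\Omega\subset\R^{1+d}$ is a family of continuous functions
\[
U_z(y;j)=k+p\cdot(y-z)_x+W_z(y;j),\qquad y\in Q_\rho(z),
\]
indexed by $z\in\Omega$ and $j=(k,p)$, with the following two properties.

\emph{(M1)} For $r\le\rho$ and $y\in Q_r(z)$, the function $W_z(y;\cdot)$ is of class $C^{1,1}$ on $(J_r,|\cdot|_r)$. Its supremum norm, its Lipschitz constant and the Lipschitz constant of its derivative are at most $\theta(r)$.

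\emph{(M2)} For $r\le\rho/2$ and $z'\in Q_r(z)\cap\Omega$ there is a map $\mathsf T:J_{2r}\to J_r$, $3$-Lipschitz for $|\cdot|_r$, such that $E(j):=U_{z'}(\cdot;\mathsf Tj)-U_z(\cdot;j)$ satisfies on $Q_r(z')$
\[
|E(j)|\le\theta(r)s^\gamma,\qquad|E(j)-E(\tilde j)|\le\theta(r)\big(s^\gamma|k-\tilde k|+s^{\gamma-1}r|p-\tilde p|\big)
\]
for all $j,\tilde j\in J_{2r}$, where $s:=r/\rho+r|p|+r|\tilde p|$.

The model is \emph{smooth with right hand side $F$} if $W_z(\cdot;j)$ is bounded in $C^3$ near $z$, locally uniformly in $(z,j)$, and $(L_{a(k)}U_z(\cdot;j))(z)=F(z,k)$.
\end{definition}

Property (M2) says that a change of base point can be compensated by a change of jet, up to an error of order $r^{\alpha+\gamma}=r^{2+\kappa}$. We say that models of the same scale \emph{converge} if $W_z(\cdot;j)$ converges uniformly for each $z$ and $j$. The limit is again a model of that scale, by the Arzel\`a--Ascoli theorem applied to the maps $\mathsf T$.

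\begin{definition}\label{Dsol}
A continuous function $u$ on a cylinder or a time slab is a \emph{solution} for the model $U$ if there is a function $p$ with the following property. Setting
\[
j(z):=(u(z),p(z)),\qquad w_z:=u-U_z(\cdot;j(z)),\qquad R_z:=L_{a(u(z))}w_z,
\]
we have as $r\downarrow0$, locally uniformly in $z$ away from the parabolic boundary,
\[
p(z)=O(1),\qquad\|w_z\|_{Q_r(z)}=O(r^\gamma),\qquad(R_z)_r(z)\to0.
\]
\end{definition}

For a smooth model, every classical solution of \eqref{cl} is a solution in this sense. Indeed, by (M1) the gradient $\nabla W_z(z;k,p)$ does not depend on $p$, so we may take $p(z):=\nabla u(z)-\nabla W_z(z;u(z),0)$. Then $w_z$, $\nabla w_z$ and $R_z$ vanish at $z$, and the $R_z$ are locally equicontinuous.

We call $u$ \emph{$(\delta,\ell)$-regular at $z$} if
\begin{equation}\label{reg}
\ell|p(z)|\le\delta\qquad\text{and}\qquad\|w_z\|_{Q_r(z)}\le\delta(r/\ell)^\gamma\quad\text{for all }r\le\ell.
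\end{equation}
This property persists when $\ell$ is decreased. For any $\delta>0$ it holds, locally uniformly, once $\ell$ is small enough. Given a second solution $\tilde u$ for the same model, we write $\dd X:=X-\tilde X$ for any quantity $X$ derived from $u$. We call $\dd u$ $(\delta,\ell)$-regular if \eqref{reg} holds for $\dd p$ and $\dd w_z$.

\medskip

The first lemma shows that regularity passes to a larger scale wherever the oscillation is small.

\begin{lemma}\label{L1}
There are $\delta_0,c_0\in(0,\frac18]$ with the following property. Let $\theta(\ell)\le\delta\le\delta_0$. Let $u$ be a solution on a cylinder which contains $Q_{4\ell}(z_0)$ away from its parabolic boundary, and let $u$ be $(\delta,\ell)$-regular on $Q_\ell(z_0)$.

i) For $r\le\ell/2$,
\begin{equation}\label{L1a}
\osc_{Q_r(z_0)}u\lesssim\delta(r/\ell)^\alpha,\qquad\ell^2|(R_{z_0})_r(z_0)|\lesssim(\delta^2+\theta(\ell))(r/\ell)^\kappa.
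\end{equation}
If $\osc_{Q_{4\ell}(z_0)}u+\theta(\ell)\le c_0\delta$, then $u$ is $(\delta,4\ell)$-regular at $z_0$.

ii) Let $\tilde u$ satisfy the same hypotheses as $u$. Suppose that $\dd u$ is $(\delta',\ell)$-regular on $Q_\ell(z_0)$ and that $\|\dd u\|_{Q_{4\ell}(z_0)}\le c_0\delta'$. Then $\dd u$ is $(\delta',4\ell)$-regular at $z_0$, and
\begin{equation}\label{L1b}
r^2|(L_{a(u(z_0))}\dd w_{z_0})_r(z_0)|\lesssim\delta\delta'(r/\ell)^\gamma\qquad\text{for }r\le\ell/2.
\end{equation}
\end{lemma}

Iterating the lemma gives the theory for small oscillation. We state it in terms of mollifications, since this is the form to which the maximum principle applies.

\begin{proposition}\label{P1}
Let $u,\tilde u$ be solutions on $Q=Q_R(z_0)$ with
\[
\omega:=\max\{\osc_Qu,\osc_Q\tilde u\}+\theta(R)\le c_0\delta_0.
\]
Let $r=\tau R$ with $\tau\le\frac1{128}$, and $L:=L_{a(u(z_0))}$. Then $\osc_{Q_r(z_0)}u\lesssim\omega\tau^\alpha$, and at the point $z_0$
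\begin{align}
|u-u_r|+r|\partial_ru_r|&\lesssim\tau^\gamma\omega+\theta(R),&R^2|Lu_r|&\lesssim\omega^2+\tau^{-2}\theta(R),\label{P1a}\\
|\dd u-\dd u_r|+r|\partial_r\dd u_r|&\lesssim(\tau^\gamma+\omega)\|\dd u\|_Q,&R^2|L\dd u_r|&\lesssim\tau^{-2}\omega\|\dd u\|_Q.\label{P1b}
\end{align}
\end{proposition}

The next statement is the central estimate of the article. It places no restriction on the oscillation.

\begin{theorem}\label{Tint}
Let $u$ be a solution on $Q_R(z_0)$ for a model of scale $\rho\ge R$, and let $M:=\osc_{Q_R(z_0)}u$. Then $u$ is $(\delta_0,\ell)$-regular on $Q_{R/2}(z_0)$ for some $\ell\gtrsim R(1+M)^{-\mm}$ with $\theta(\ell)\le\delta_0$, and
\[
[u]_{\alpha,Q_{R/2}(z_0)}\lesssim R^{-\alpha}(1+M)^{\mm}.
\]
\end{theorem}

We turn to the initial value problem. From here on, models are given on all of $\R^{1+d}$ and solutions are periodic in $x$. The period does not enter the constants.

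\begin{proposition}\label{P2}
Let $u,\tilde u\in C^\beta([0,T]\times\R^d)$ be solutions for $t>0$, with initial values $u_0,\tilde u_0$.

i) There is $c_1>0$ such that $T\le\ell^2$ and $\ell^\beta[u_0]_\beta+\theta(\ell)\le c_1$ imply
\[
\ell^\beta[u]_\beta\lesssim\ell^\beta[u_0]_\beta+\theta(\ell).
\]

ii) We have $\|u-\tilde u\|\le C\|u_0-\tilde u_0\|$, where $C$ depends also on $\rho$, $T$, $[u]_\beta$ and $[\tilde u]_\beta$.
\end{proposition}

Together with the comparison principle, these results give a global theory. Nothing is assumed about the size of $F^n$, which contains the divergent counterterms.

\begin{theorem}\label{Tglob}
Let $U^n$ be smooth models of scale $\rho$ for coefficients $a^n$, with right hand sides $F^n$ as in (F2) and of a common period. Let $u^n$ be the classical solutions of \eqref{cl} with data $u^n_0$.

i) For all $t>0$,
\begin{gather}
\min u^n_0-1-Ct\rho^{-2}\le u^n(t,\cdot)\le\max u^n_0+1+Ct\rho^{-2}\qquad\text{with }C\lesssim1,\label{G1}\\
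[u^n]_{\alpha,[t/2,t]\times\R^d}\lesssim\min\{\rho,\sqrt t\}^{-\alpha}\big(1+\osc u^n_0+t\rho^{-2}\big)^{\mm},\label{G2}\\
[u^n]_{\beta,[0,t]\times\R^d}\lesssim\big(1+t+\rho^{-1}+[u_0^n]_\beta\big)^{\mm}.\label{G3}
\end{gather}

ii) Suppose that $U^n\to U$, that $a^n\to a$ locally uniformly, and that $u^n_0\to u_0$ uniformly with bounded $C^\beta$ norms. Then $u^n$ converges locally uniformly on $[0,\infty)\times\R^d$. The limit is the unique periodic solution for $(a,U)$ with datum $u_0$ that is of class $C^\beta$ on bounded time intervals.
\end{theorem}

It remains to produce models. For $\alpha>\frac23$ the input consists of commutator bounds like those of \cite{OW}. Let $f$ be smooth, periodic and mean-free, and $v(\cdot,b):=I_bf$. Let $\mu=\mu(\cdot,b)$ stand for $f$ or an entry of $\nabla^2v$. Given smooth functions $g_\mu(b)$, set $v\diamond\mu:=v\mu-g_\mu$, and suppose that
\begin{equation}\label{N}
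\|f\|_{\alpha-2}\le N,\qquad\big\|\partial_b^i\big((v\diamond\mu)_r-v\mu_r\big)\big\|\le N^2r^{2\alpha-2}\quad(r\le1,\ b\in\mathfrak A,\ i\le2).
\end{equation}

\begin{lemma}\label{Lmod}
Let $\frac23<\alpha<1$ and $\gamma=2\alpha$, and assume \eqref{ell} and \eqref{N}. There is a smooth model with right hand side
\[
F(z,k)=\sigma(k)f(z)-h(k),\qquad h:=\sigma'\sigma\,g_f(a)+\sigma^2a':g_{\nabla^2v}(a).
\]
For every $\Lambda\ge1$ it has scale $\min\{\Lambda,(C_\Lambda N)^{-1/\alpha}\}$. If along a sequence $N$ stays bounded, and $f$ and all $(v\diamond\mu)(\cdot,b)$ converge in $C^{\alpha-2}$, then the models converge. The limit depends only on the limits of these distributions.
\end{lemma}

For smaller $\alpha$, one expands in the number $m$ of noises and the degree $n$ in $p$. The next lemma shows that (M2) follows from the corresponding identity between formal power series. It does not distinguish between additive and multiplicative noise.

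\begin{lemma}\label{Lgrad}
Let $\frac2\alpha\notin\mathbb N$. For $m\ge1$, $n\ge0$ with $m\alpha+n<2$, suppose we are given continuous functions $\Pi_z^{mn}(\cdot;k,p)$ and vectors $\pi^{mn}_{z'z}(k,p)$, smooth in $k$ and homogeneous polynomials of degree $n$ in $p$. Assume that for $r\le\rho$, $y,z'\in Q_r(z)$ and all $i\ge0$,
\begin{equation}\label{gb}
|\partial_k^i\Pi_z^{mn}(y;k,p)|+r|\partial_k^i\pi^{mn}_{z'z}(k,p)|\le C_i\,\theta(r)^m(r|p|)^n.
\end{equation}
For a real parameter $\vartheta$ set
\[
U_z^\vartheta(y;j):=k+p\cdot(y-z)_x+\sum\vartheta^m\Pi_z^{mn}(y;j),\qquad\mathsf T^\vartheta j:=\Big(U_z^\vartheta(z';j),\,p+\sum\vartheta^m\pi_{z'z}^{mn}(j)\Big).
\]
Assume that the Taylor expansion of $U^\vartheta_{z'}(y;\mathsf T^\vartheta j)-U_z^\vartheta(y;j)$ at $(\vartheta,p)=0$ contains no term of bidegree $(m,n)$ with $m\alpha+n<2$. Then $U^1$ is a model of scale $c\rho$, for some $\gamma=\gamma(\alpha)$ and some $c>0$ depending on $d$, $\alpha$ and the $C_i$.
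\end{lemma}

\section{Stochastic bounds}\label{s:stoch}

We write the noise as $f(z)=\sum_{\zeta\ne0}\hat C(\zeta)^{1/2}e^{i\zeta\cdot z}\mathsf g_\zeta$, with $\zeta\in(2\pi\mathbb Z)^{1+d}$. Here $\hat C\ge0$ is even, and the $\mathsf g_\zeta$ are standard complex Gaussians, independent apart from $\mathsf g_{-\zeta}=\bar{\mathsf g}_\zeta$. With $|\zeta|$ the parabolic norm, our assumption is that for some $\nu>0$ and all $R\ge1$
\begin{equation}\label{A}
\sum_{|\zeta|\le R}\hat C(\zeta)\lesssim R^{4-2\alpha'},\qquad\sum_{|\zeta|\ge R,\ |\zeta+\zeta'|\le R}|\zeta|^{\nu-4}\hat C(\zeta)\hat C(\zeta')\lesssim R^{4-4\alpha'+\nu}.
\end{equation}
The first condition fixes the regularity of $f$, and the second keeps the variance of the products finite. If \eqref{A} holds for some $\nu$, it holds for all smaller ones. In the stochastic estimates, constants may depend also on $\varphi$, $\alpha'$, $\nu$ and the constants in \eqref{A}.

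\begin{proposition}\label{Pst}
Assume \eqref{A} with $\frac23<\alpha<\alpha'<1$, and set $g_\mu:=\langle v_\eps\mu_\eps\rangle$. There is a random variable $N>0$ with moments of all orders such that \eqref{N} holds for $f_\eps$, for all $\eps\in(0,1]$. Almost surely, $f_\eps$ and $(v_\eps\diamond\mu_\eps)(\cdot,b)$ converge in $C^{\alpha-2}$ for all $b\in\mathfrak A$, and the limits do not depend on $\varphi$.
\end{proposition}

We conclude the section with examples. For mean-free spatial white noise in $d=2$ and small $\nu$, the sums in \eqref{A} are of order $R^2$ and $R^\nu$, so that every $\alpha'<1$ is admissible. The assumption of \cite{OW} is $d=1$ and
\[
\hat C(\zeta)\le(1+|\zeta_x|)^{-\lambda_1}(1+|\zeta_t|)^{-\lambda_2/2},\qquad\lambda_1+\lambda_2=2\alpha'-1,\quad\lambda_1<1,\quad\lambda_2<2.
\]
This gives the first bound in \eqref{A}. In the second, the sum over $\zeta'$ is $\lesssim R^3(R+|\zeta_x|)^{-\lambda_1}(R^2+|\zeta_t|)^{-\lambda_2/2}$. Splitting into the boxes $R+|\zeta_x|\sim K_1$, $R^2+|\zeta_t|\sim K_2^2$, we are left with
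\[
R^3\sum_{K_1,K_2\ge R\text{ dyadic}}\max\{K_1,K_2\}^{\nu-4}K_1^{1-2\lambda_1}K_2^{2-2\lambda_2}.
\]
Since $\lambda_2>-\frac23$ and $\lambda_1+\lambda_2>0$, this is $\lesssim R^{4-4\alpha'+\nu}$ for small $\nu$, provided $\lambda_1>-\frac32$. In particular, noise that is white in time with $\lambda_1>\frac13$ is covered.

The condition $\lambda_1>-\frac32$ is automatic for $\alpha'\ge\frac34$. It is not listed in the arXiv version of \cite{OW}, but it cannot be omitted. For time-independent noise with $\hat C(0,\zeta_x)=(1+|\zeta_x|)^{-\lambda_1}$, the variance of the spatial mean of $v_\eps f_\eps$ tends to a multiple of $\sum|\zeta|^{-4}\hat C(\zeta)^2$, which is infinite for $\lambda_1\le-\frac32$.

\section{Proofs for the deterministic analysis}

\subsection{Proof of Theorem \ref{Tglob}}
We drop the index $n$ in the first two steps.

\step{1} Supremum bound. This is the argument of \cite{ES}. Let $\bar u$ be the classical solution that equals a constant $k$ at time $t_0$. We apply Proposition \ref{P2} i) with $\ell=c\rho$ for a small $c$. It gives $|\bar u-k|\le1$ up to time $t_0+c^2\rho^2$, whatever the values of $k$ and $t_0$. We choose $k=\max u(t_0,\cdot)$ or $k=\min u(t_0,\cdot)$ and use the comparison principle from (F2). Iterating yields \eqref{G1}.

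\step{2} H\"older bounds. We apply Theorem \ref{Tint} with $R=\min\{\rho,\sqrt t/2\}$ around every point of $[t/2,t]\times\R^d$, bounding $M$ by \eqref{G1}. This controls the increments over distances at most $R/2$. Larger distances are controlled by \eqref{G1} itself, and \eqref{G2} follows.

Next, we choose $\ell\le1$ as in Proposition \ref{P2} i), with $\ell^{-1}\lesssim(1+\rho^{-1}+[u_0]_\beta)^{\mm}$. That proposition covers the times up to $\ell^2$, and \eqref{G2} covers the later ones. Since \eqref{G3} allows any fixed power, it suffices to bound increments over distances at most $1$ in this way, and to use \eqref{G1} otherwise. Here the oscillation of $u_0$ is needed only locally: by periodicity it is bounded by $[u_0]_\beta$ times a constant depending on the period, on which the constant in \eqref{G3} is allowed to depend. This proves \eqref{G3}.

\step{3} Passage to the limit. By i), a subsequence of $u^n$ converges locally uniformly to some $u$ of class $C^\beta$ with $u(0,\cdot)=u_0$. By Theorem \ref{Tint} and \eqref{L1a}, on each compact subset of $\{t>0\}$ we have
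\[
|p^n(z)|\le C,\qquad\|w^n_z\|_{Q_r(z)}\le Cr^\gamma,\qquad|(R^n_z)_r(z)|\le Cr^\kappa\qquad(r\le r_0),
\]
with $C$ and $r_0$ independent of $n$. For each $z$, let $p(z)$ be a limit point of $p^n(z)$. Along the corresponding subsequence, $w_z^n\to w_z$ uniformly on $Q_{r_0}(z)$ by (M1), if $r_0$ is small. So the three bounds pass to the limit, and $u$ is a solution for $(a,U)$. By Proposition \ref{P2} ii) it is the only one, hence the whole sequence converges. \qed

\subsection{Proof of Proposition \ref{P2}}
Let $\omega(t)$ be $\theta(\sqrt t)$ plus the supremum over $x$ of the oscillation of $u$ on $Q_{\sqrt t}(t,x)$. This function is continuous and of order $t^{\beta/2}$ as $t\downarrow0$. We use Proposition \ref{P1} on $Q_R(t,x)$ with $R=\sqrt t/2$, and mollify on a time-dependent scale $r(t)$. In both parts $r'/r\lesssim1/t$. Hence for $\bar w(t,x):=w_{r(t)}(t,x)$,
\begin{equation}\label{var}
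|(\partial_t-a(u):\nabla^2)\bar w|\lesssim|(\partial_t-a(u):\nabla^2)w_r|+t^{-1}r|\partial_rw_r|.
\end{equation}

\step{1} Proof of i). By scaling we may take $\ell=1$. Set $K:=[u_0]_\beta+\theta(1)$. Let $\delta_1\le c_0\delta_0$, and let $T'\le T$ be such that $\omega\le\delta_1$ on $(0,T']$. We claim that for a small enough $\delta_1$,
\begin{equation}\label{O}
O:=\sup_{t\le T'}t^{-\beta/2}\omega(t)\lesssim K.
\end{equation}
Indeed, take $r(t)=\tau R$ with a constant $\tau$, and note that $\theta(\sqrt t)\le Kt^{\beta/2}$. From \eqref{P1a} and \eqref{var} we obtain
\[
|u-\bar u|\le Gt^{\beta/2},\qquad|(\partial_t-a(u):\nabla^2)\bar u|\le Gt^{\beta/2-1},\qquad G\lesssim(\tau^\gamma+\delta_1)O+\tau^{-2}K.
\]
The function $\Phi:=(|x-x_0|^2+2d\lambda^{-1}t)^{\beta/2}$ satisfies $(\partial_t-a(u):\nabla^2)\Phi\ge0$. Since $\bar u$ is bounded and attains the initial value $u_0$ continuously, the maximum principle gives
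\[
|\bar u(t,x)-u_0(x_0)|\le[u_0]_\beta\Phi(t,x)+\tfrac2\beta Gt^{\beta/2}.
\]
Therefore $O\lesssim K+G$. As $O$ is finite, choosing $\tau$ and $\delta_1$ small yields \eqref{O}.

For small $c_1$, \eqref{O} implies $\omega\le\delta_1/2$ on $(0,T']$. By continuity we may thus take $T'=T$. Now consider $z=(t,x)$ and an earlier point $z'$. If $|z-z'|\le\sqrt t/256$, Proposition \ref{P1} gives
\[
|u(z)-u(z')|\lesssim Kt^{\beta/2}(|z-z'|/\sqrt t)^\alpha\lesssim K|z-z'|^\beta.
\]
Otherwise, the same bound follows from \eqref{O} by comparing both values with $u_0$.

\step{2} Proof of ii). Constants may now depend on $\rho$, $[u]_\beta$ and $[\tilde u]_\beta$. For both solutions we have $\omega(t)\le Ct^{\beta/2}$ for $t\le1$. Let $D(t):=\sup_{t'\le t}\|\dd u(t',\cdot)\|$. We choose $r(t)=\tau(t)R$ with $\tau(t):=t^{\beta/8}$. For small $t$, \eqref{P1b} and \eqref{var} give
\[
|\dd u-\overline{\dd u}|\le Ct^{\beta/8}D(t),\qquad|(\partial_t-a(u):\nabla^2)\overline{\dd u}|\le Ct^{\beta/8-1}D(t).
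\]
The maximum principle yields $D(t)\le D(0)+Ct^{\beta/8}D(t)$. Thus $D(t_0)\le2D(0)$ for some $t_0$ with the stated dependence, and we iterate. \qed

\subsection{Proof of Theorem \ref{Tint}}
We verify the hypothesis of Lemma \ref{LD} with $\delta=\delta_0$ and some $\Gamma\lesssim(1+M)^{\mm}$. Suppose that $u$ is $(\delta_0,\ell)$-regular on $Q_{\Gamma\ell}(z)\subset Q_{3R/4}(z_0)$, and rescale so that $\ell=1$. Then $\Gamma\le R\le\rho$, so that $\theta(1)\le\Gamma^{-\alpha}$. We take $\Gamma$ so large that this is at most $\delta_0$.

\step{1} The equation above the scale $\ell$. Let $4\le\Gamma_1\le\Gamma-4$ and $r\le\frac12$. We claim that on $Q_{\Gamma_1}(z)$
\begin{equation}\label{meso}
|u-u_r|\lesssim r^\alpha,\qquad|(\partial_t-a(u):\nabla^2)u_r|\lesssim r^\kappa+\Gamma^{-\alpha}r^{-2}.
\end{equation}
The first estimate is contained in \eqref{L1a}. For the second we use that $u-w_y-W_y(\cdot;j(y))$ is affine for every base point $y$. Hence
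\[
(L_{a(u(y))}u_r)(y)=(R_y)_r(y)+\big(L_{a(u(y))}W_y(\cdot;j(y))\big)_r(y).
\]
The first term is bounded by \eqref{L1a}, and the second by (M1) and \eqref{moll}.

\step{2} Conclusion. We apply (F1) to $u_r$, whose oscillation is at most $M$. With \eqref{meso} this gives
\[
\osc_{Q_4(z)}u+\theta(1)\lesssim\Gamma_1^{-\alpha_0}M+\Gamma_1^2\big(r^\kappa+\Gamma^{-\alpha}r^{-2}\big)+r^\alpha.
\]
We choose first $\Gamma_1$, then $r^{-1}$, and finally $\Gamma$, each as a large constant times a power of $1+M$. In this way the left hand side becomes at most $c_0\delta_0$. By Lemma \ref{L1} i), $u$ is $(\delta_0,4)$-regular at $z$.

Lemma \ref{LD} now gives the first assertion with $\ell=R/(4\Gamma)$. The H\"older bound follows from \eqref{L1a} for distances at most $\ell/2$, and from the definition of $M$ for larger ones. \qed

\subsection{Proof of Proposition \ref{P1}}
Set $\delta:=\omega/c_0$. By Lemma \ref{L1} i) and Lemma \ref{LD} with $\Gamma=4$, both solutions are $(\delta,R/16)$-regular on $Q_{R/2}(z_0)$. The bound on the oscillation is then \eqref{L1a}. Up to an affine function, $u$ equals $w_{z_0}+W_{z_0}(\cdot;j(z_0))$. On $Q_r(z_0)$ these two terms are $\lesssim\tau^\gamma\omega$ and $\le\theta(R)$, respectively. Together with \eqref{moll} and \eqref{L1a} this gives \eqref{P1a}.

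For the differences we may assume $\delta':=\|\dd u\|_Q/c_0>0$. We apply Lemma \ref{L1} ii) and Lemma \ref{LD} on $Q_{R/2}(z_0)$, with $\Gamma=8$. It follows that $\dd u$ is $(\delta',R/64)$-regular on $Q_{R/4}(z_0)$. On $Q_r(z_0)$ we thus have $|\dd w_{z_0}|\lesssim\tau^\gamma\delta'$ and, by (M1), $|\dd W_{z_0}|\lesssim\omega\delta'$. Now \eqref{P1b} follows from \eqref{moll}. \qed

\subsection{Proof of Lemma \ref{L1}}
We rescale so that $\ell=1$ and write $\theta_1:=\theta(1)\le\delta$. For small $\delta_0$ we have $\rho\ge4$. Pairs $z,z'$ will always lie in $Q_1(z_0)$, with $z'\in Q_r(z)$ and $r\le\frac12$. For such pairs $j(z)\in J_{2r}$, and the quantity $s$ in (M2) is at most $r$.

\step{1} Change of base point. We claim that
\begin{equation}\label{cb}
|u(z')-u(z)|\lesssim\delta r^\alpha,\qquad\|w_z-w_{z'}\|^*_{Q_r(z')}\lesssim\theta_1r^{\alpha+\gamma}.
\end{equation}
The first estimate is immediate from \eqref{reg} and (M1). For the second, set
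\[
e=(e_0,e_1):=j(z')-\mathsf Tj(z),\qquad j_\varsigma:=\mathsf Tj(z)+\varsigma e\in J_r\quad(0\le\varsigma\le1).
\]
Since $w_z-w_{z'}=U_{z'}(\cdot;j(z'))-U_z(\cdot;j(z))$, we have on $Q_r(z')$
\begin{equation}\label{id}
w_z-w_{z'}=e_0+e_1\cdot(\cdot-z')_x+\int_0^1\partial_jW_{z'}(\cdot;j_\varsigma)e\,d\varsigma+E(j(z)).
\end{equation}
The left hand side is $\lesssim\delta r^\gamma$. The affine term has supremum norm exactly $|e|_r$. The integral is at most $\theta_1r^\alpha|e|_r$, and $|E|\le\theta_1r^{\alpha+\gamma}$. Absorbing the integral, we find
\begin{equation}\label{e}
|e|_r\lesssim\delta r^\gamma.
\end{equation}
Inserting this into \eqref{id} proves \eqref{cb}.

\step{2} Reconstruction. We claim that for $z\in Q_{1/2}(z_0)$ and $r\le\frac12$
\begin{equation}\label{rec}
|(R_z)_r(z)|\lesssim(\delta^2+\theta_1)r^\kappa.
\end{equation}
Indeed, for any pair $z,z'$ we have
\begin{equation}\label{RR}
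R_z-R_{z'}=L_{a(u(z))}(w_z-w_{z'})+\big(a(u(z'))-a(u(z))\big):\nabla^2w_{z'}.
\end{equation}
By \eqref{cb}, \eqref{reg} and \eqref{moll}, this gives $|(R_z-R_{z'})_r(z')|\lesssim(\delta^2+\theta_1)r^\kappa$. We use this with $r/2$ in place of $r$. By \eqref{semi},
\[
|(R_z)_r(z)|\le\sup_{z'\in Q_{r/2}(z)}|(R_{z'})_{r/2}(z')|+C(\delta^2+\theta_1)r^\kappa.
\]
Under iteration all points stay in $Q_r(z)$. The supremum tends to zero by Definition \ref{Dsol}, and the errors are summable because $\kappa>0$. This proves \eqref{rec}, and with it \eqref{L1a}.

\step{3} Passage to the larger scale. Let $b:=a(u(z_0))$. Then $L_bw_z=R_z+(a(u(z))-b):\nabla^2w_z$. By Steps 1 and 2, Lemma \ref{LS} applies with $A=\delta$ and $B\lesssim\delta^2+\theta_1$. By (M1) we also have $\|w_{z_0}\|^*_{Q_{1/2}(z_0)}\le\osc_{Q_4(z_0)}u+\theta_1\le c_0\delta$. Hence
\[
\sup_{r\le1/2}r^{-\gamma}\|w_{z_0}\|_{Q_r(z_0)}\lesssim\epsilon\delta,\qquad\epsilon:=\tau^{2-\gamma}+\tau^{-6}(c_0+\delta_0).
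\]
Now we use the identity
\begin{equation}\label{triv}
p(z_0)\cdot(\cdot-z_0)_x+w_{z_0}=u-u(z_0)-W_{z_0}(\cdot;j(z_0)),
\end{equation}
whose right hand side is $\lesssim c_0\delta$ on $Q_4(z_0)$. Evaluated on $Q_{1/2}(z_0)$, it gives $|p(z_0)|\lesssim\epsilon\delta$. Evaluated on $Q_4(z_0)$, it then gives $\|w_{z_0}\|_{Q_4(z_0)}\lesssim\epsilon\delta$. We choose first $\tau$ and then $c_0,\delta_0$ small. This makes $\epsilon$ small enough for $u$ to be $(\delta,4)$-regular at $z_0$.

\step{4} Change of base point for differences. We claim that
\begin{equation}\label{dcb}
\big|\dd\big(a(u(z'))-a(u(z))\big)\big|\lesssim\delta'r^\alpha,\qquad\|\dd w_z-\dd w_{z'}\|^*_{Q_r(z')}\lesssim\delta\delta'r^{\alpha+\gamma}.
\end{equation}
We have $|\dd u|+|\dd p|\lesssim\delta'$ on $Q_1(z_0)$. By (M1) and the regularity of $\dd u$, this gives $|\dd u(z')-\dd u(z)|\lesssim\delta'r^\alpha$. Since $a'$ is Lipschitz, the first estimate follows from this and \eqref{cb}.

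For the second, we subtract the two versions of \eqref{id}. The left hand side is $\lesssim\delta'r^\gamma$, and the affine term has norm $|\dd e|_r$. By (M2), $|\dd E|\lesssim\theta_1\delta'r^{\alpha+\gamma}$. The difference of the integrands is
\[
\partial_jW_{z'}(\cdot;j_\varsigma)\,\dd e+\big(\partial_jW_{z'}(\cdot;j_\varsigma)-\partial_jW_{z'}(\cdot;\tilde j_\varsigma)\big)\tilde e.
\]
Since $\mathsf T$ is Lipschitz, $|\dd j_\varsigma|_r\lesssim\delta'$. By (M1) and \eqref{e}, the last display is therefore $\lesssim\theta_1r^\alpha(|\dd e|_r+\delta\delta'r^\gamma)$. As in Step 1 we conclude that $|\dd e|_r\lesssim\delta'r^\gamma$, and then \eqref{dcb}.

\step{5} Proof of ii). We take the difference of the two versions of \eqref{RR} and distribute $\dd$ over the factors. By \eqref{cb} and \eqref{dcb}, each of the four resulting terms, mollified on scale $r$ and evaluated at $z'$, is $\lesssim\delta\delta'r^\kappa$. The argument of Step 2 gives $|(\dd R_z)_r(z)|\lesssim\delta\delta'r^\kappa$ for $z\in Q_{1/2}(z_0)$. Moreover,
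\[
L_b\dd w_z=\dd R_z+\dd\big(a(u(z))\big):\nabla^2\tilde w_z+(a(u(z))-b):\nabla^2\dd w_z.
\]
Hence $|(L_b\dd w_z)_r(z)|\lesssim\delta\delta'r^{\gamma-2}$, which contains \eqref{L1b}.

So Lemma \ref{LS} applies to $\dd w$, with $A=\delta'$ and $B\lesssim\delta\delta'$. By (M1), the difference of the right hand sides of \eqref{triv} is $\lesssim(c_0+\delta_0)\delta'$ on $Q_4(z_0)$. We conclude as in Step 3. \qed

\subsection{Proof of Lemma \ref{Lmod}}
Constants may depend on $\Lambda$.

\step{1} Construction. We suppress the argument $k$ and write $L:=L_{a(k)}$, $I:=I_{a(k)}$. Set $Z:=\sigma(k)v(\cdot,a(k))$ and $Z':=\partial_kZ$. Then $LZ=\sigma f$, and differentiation in $k$ gives
\[
LZ'=G:=\sigma'f+\sigma a':\nabla^2v,\qquad ZG-h=\sigma'\sigma\,v\diamond f+\sigma^2a':(v\diamond\nabla^2v).
\]
We define
\begin{gather*}
S:=I(ZG-h)+t\int_{\T^{1+d}}(ZG-h),\qquad H:=2I(a\nabla Z'),\\
Y_z:=S-Z(z)Z'+p\cdot\big((\cdot-z)_xZ'+H\big)-l_z,\qquad W_z:=Z-Z(z)+Y_z.
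\end{gather*}
Here $l_z$ is the affine function for which $Y_z$ and $\nabla Y_z$ vanish at $z$. We have
\[
LY_z=\big(Z-Z(z)+p\cdot(\cdot-z)_x\big)G-h,
\]
so that $(LU_z)(z)=\sigma f(z)-h$, as required.

\step{2} Size. Write $Y_z=Y_z^0+p\cdot Y_z^1$ and $\vartheta:=Nr^\alpha$. We claim that on $Q_r(z)$, for $r\le\Lambda$,
\begin{equation}\label{size}
|\partial_k^i(Z-Z(z))|\lesssim\vartheta\quad(i\le3),\qquad|\partial_k^iY^0_z|\lesssim\vartheta^2,\quad|\partial_k^iY_z^1|\lesssim r\vartheta\quad(i\le2).
\end{equation}
The first and the third estimate follow from (F3), because
\[
Y_z^1=(\cdot-z)_x(Z'-Z'(z))+H-H(z)-(\cdot-z)_x\cdot\nabla H(z).
\]
The function $Y_z^0$ is a linear combination, with coefficients $\sigma'\sigma$ and $\sigma^2a'$, of the functions
\[
V_z:=I_b(v\diamond\mu)+t\int_{\T^{1+d}}v\diamond\mu-v(z)I_b\mu-\text{affine}
\]
at $b=a(k)$. These are normalized at $z$ in the same way as $Y_z$.

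We apply Lemma \ref{LS} to $w_z=\partial_b^iV_z$, successively for $i=0,1,2$. Up to an affine function, $V_z-V_{z'}$ equals $(v(z')-v(z))(I_b\mu-I_b\mu(z'))$. So the second hypothesis of that lemma holds with $B\lesssim N^2$. Since $L_bV_z=v\diamond\mu-v(z)\mu$, the third hypothesis follows from \eqref{N}. For $i\ge1$ there are additional terms $\nabla^2\partial_b^{i-1}V_z$, which are controlled by the previous case and \eqref{moll}. By \eqref{N} we have $\|\partial_b^i(v\diamond\mu)\|_{\alpha-2}\lesssim N^2$, and so $\|w_z\|^*_{Q_{1/2}(z)}\lesssim N^2$ by (F3).

The quantity $A:=\sup_z\sup_{r\le1/2}r^{-2\alpha}\|w_z\|_{Q_r(z)}$ is finite, as $f$ is smooth. For small $\tau$ it can be absorbed, which gives $A\lesssim N^2$. This also bounds the coefficients of the affine part by a multiple of $N^2$. Hence the estimate extends to $r\le\Lambda$, and \eqref{size} is proved. It implies (M1) for the stated scale.

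\step{3} Proof of (M2). Let $X:=Z(z')-Z(z)+p\cdot(z'-z)_x$. By the definition of $Y$ there is a vector $\pi=\pi(k,p)$, affine in $p$, such that
\begin{equation}\label{YY}
Y_z=Y_{z'}+X(Z'-Z'(z'))+Y_z(z')+\pi\cdot(\cdot-z')_x.
\end{equation}
We set $\mathsf Tj=(\hat k,\hat p):=(k+X+Y_z(z'),\,p+\pi)$. Fix $y\in Q_r(z')$ and let $D(k):=Z(y,k)-Z(z',k)$. Then \eqref{YY} gives
\[
E=\big[D(\hat k)-D(k)-D'(k)(\hat k-k)\big]+D'(k)Y_z(z';j)+\big[Y_{z'}(y;\mathsf Tj)-Y_{z'}(y;j)\big].
\]
Let $\varsigma:=\vartheta+r|p|\lesssim1$. From \eqref{size} and \eqref{YY} we read off the following bounds.
\begin{itemize}
\item The difference $\hat k-k$ and its $k$-derivative are $\lesssim\varsigma$, while $r^{-1}|\nabla_p\hat k|\lesssim1$.
\item The quantities $Y_z(z')$ and $r\pi$ and their $k$-derivatives are $\lesssim\vartheta\varsigma$, while $r^{-1}\nabla_p$ of either is $\lesssim\vartheta$.
\end{itemize}
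Taylor's formula and \eqref{size} then give
\[
|E|+|\partial_kE|\lesssim\vartheta\varsigma^2,\qquad r^{-1}|\nabla_pE|\lesssim\vartheta\varsigma.
\]
We have $\vartheta\le\theta(r)/C_\Lambda$ and $\varsigma\lesssim s^\alpha$. Since $2\alpha=\gamma$ and $\alpha\ge\gamma-1$, the bounds on $E$ in (M2) follow for large $C_\Lambda$. The map $\mathsf T$ differs from $(k+p\cdot(z'-z)_x,p)$ by a map whose size and Lipschitz constant are $\lesssim\vartheta$. It therefore has the required properties.

\step{4} Convergence. By (F3), the functions $Z$, $Z'$, $S$ and $H$ converge locally uniformly. It remains to consider the slope of $l_z$. For two members of the sequence, \eqref{size} bounds the difference of the slopes by $r^{-1}o(1)+Cr^{2\alpha-1}$, for every $r\le1$. So the slopes form a Cauchy sequence. The last assertion follows by interlacing two sequences. \qed

\subsection{Proof of Lemma \ref{Lgrad}}
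Up to a constant factor, (M1) is contained in \eqref{gb}. Since $\frac2\alpha\notin\mathbb N$, no pair with $m\ge1$ satisfies $m\alpha+n=2$. We choose $\gamma\in(2-\alpha,2)$ such that $m\alpha+n>2$ implies $m\alpha+n\ge\alpha+\gamma$ for $m\ge1$.

Fix $r\le\rho/2$, $z'\in Q_r(z)$ and $y\in Q_r(z')$. Let $\mathcal E(\vartheta,k,P)$ be the difference in the hypothesis, evaluated at the parameter $\vartheta/\theta(r)$ and at $p=P/r$. By \eqref{gb}, all derivatives of $\mathcal E$ are bounded for $|\vartheta|,|P|\le1$, uniformly in $k,r,y,z,z'$. Moreover $\mathcal E(0,k,P)=0$, so that $\mathcal E=\vartheta\mathcal F$.

By assumption, for every $k$ the Taylor expansion of $\mathcal F$ in $(\vartheta,P)$ contains only terms of bidegree $(m-1,n)$ with $(m-1)\alpha+n\ge\gamma$. We expand to an order above $\frac2\alpha+1$ and evaluate at $\vartheta=\theta(r)\le s^\alpha$ and $|P|\le s$. This gives
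\[
|\mathcal F|+|\partial_k\mathcal F|\lesssim s^\gamma,\qquad|\nabla_P\mathcal F|\lesssim s^{\gamma-1}.
\]
These are the bounds of (M2) for $\mathsf T=\mathsf T^1$, up to a constant factor. Replacing $\rho$ by $c\rho$ absorbs the constants. It also gives the required properties of $\mathsf T$, as in Step 3 of the previous proof. \qed

\section{Proof of the stochastic bounds}

We prove Proposition \ref{Pst}, and may assume $\nu<\alpha'-\alpha$. We write $r\zeta:=(r^2\zeta_t,r\zeta_x)$ and $\hat\psi(\zeta):=\int\psi^1(y)e^{i\zeta\cdot y}dy$.

\step{1} Representation. The commutator $\mathcal C:=\partial_b^i((v_\eps\diamond\mu_\eps)_r-v_\eps\mu_{\eps r})(z)$ has components in the zeroth and the second Wiener chaos. The kernel of the latter is
\[
e^{i(\zeta+\zeta')\cdot z}\,\mathcal M(\zeta,\zeta',b)\,\hat\varphi(\eps\zeta)\hat\varphi(\eps\zeta')\,\big[\hat\psi(r(\zeta+\zeta'))-\hat\psi(r\zeta')\big]\,\big(\hat C(\zeta)\hat C(\zeta')\big)^{1/2}.
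\]
The multiplier $\mathcal M$ and its $b$-derivatives are $\lesssim|\zeta|^{-2}$. The square bracket and its $r\partial_r$-derivative are bounded by a multiple of
\[
e_r:=\begin{cases}r|\zeta|(1+r|\zeta'|)^{-10}&\text{if }r|\zeta|\le1,\\(1+r|\zeta'|)^{-10}+(1+r|\zeta+\zeta'|)^{-10}&\text{otherwise}.\end{cases}
\]
The expectation of $\mathcal C$ is $-\sum_\zeta\mathcal M(\zeta,-\zeta,b)|\hat\varphi(\eps\zeta)|^2\hat\psi(-r\zeta)\hat C(\zeta)$.

\step{2} Two sums. We claim that
\begin{gather*}
\sum_\zeta|\zeta|^{\frac\nu2-2}(1+r|\zeta|)^{-10}\hat C(\zeta)\lesssim r^{2\alpha'-2-\frac\nu2},\\
\sum_{\zeta,\zeta'}|\zeta|^{-4}e_r^2\,(|\zeta|+|\zeta'|)^\nu\hat C(\zeta)\hat C(\zeta')\lesssim r^{4\alpha'-4-\nu}.
\end{gather*}
By dyadic decomposition, the first condition in \eqref{A} gives the first estimate, as well as
\begin{gather*}
\sum_{r|\zeta|\le1}|\zeta|^{-2}\hat C(\zeta)\lesssim r^{2\alpha'-2},\qquad\sum_{r|\zeta|>1}|\zeta|^{\nu-4}\hat C(\zeta)\lesssim r^{2\alpha'-\nu},\\
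\sum_{\zeta'}(1+r|\zeta'|)^{-10}\hat C(\zeta')\lesssim r^{2\alpha'-4}.
\end{gather*}
These control the double sum, except for the part of $e_r$ involving $\zeta+\zeta'$. For that part we sum over dyadic $R\ge1/r$ the contributions of $|\zeta+\zeta'|\le R$, with weight $(rR)^{\nu-20}$. The terms with $|\zeta|\ge R$ contribute $R^{4-4\alpha'+\nu}$, by the second condition in \eqref{A}. For $1/r<|\zeta|<R$ we have $|\zeta'|\le2R$, and these terms contribute $r^{2\alpha'-\nu}R^{4-2\alpha'}$. Summing over $R$ proves the claim.

\step{3} Conclusion. We regard $\mathcal C$ as a random field in $\varpi=(z,b,\eps,\log r)$, with $\eps\in[0,1]$ and $r\in[r_0/2,r_0]$. When $\varpi$ is replaced by $\varpi'$, each factor in Step 1 changes by at most its bound times
\[
C\min\{1,|\varpi-\varpi'|(|\zeta|+|\zeta'|)^2\}\lesssim|\varpi-\varpi'|^{\nu/4}(|\zeta|+|\zeta'|)^{\nu/2},
\]
where $|\varpi-\varpi'|$ is the Euclidean distance. By Step 2, $\mathcal C$ is well defined also for $\eps=0$, where it does not involve $\varphi$. It is bounded and $\frac\nu4$-H\"older continuous in $L^2(\langle\cdot\rangle)$, with constant $\lesssim r_0^{2\alpha'-2-\nu/2}$.

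By the equivalence of moments in a finite Wiener chaos and Kolmogorov's theorem, the same bound holds for every moment of its $C^{\nu/8}$ norm in $\varpi$. In the same way, the field $(f_\eps)_r(z)$ has the bound $r_0^{\alpha'-2-\nu/2}$. We multiply by $r_0^{2-2\alpha}$ and $r_0^{2-\alpha}$, respectively, and sum over dyadic $r_0\le1$. This gives \eqref{N}, and the almost sure convergence of both quantities in the norms of \eqref{N}. The convergence of $v_\eps\diamond\mu_\eps$ follows from $(v\diamond\mu)_r=\mathcal C+v\mu_r$, where $i=0$, and (F3). \qed

\section{Proofs of Theorems \ref{T1}, \ref{T2} and \ref{T3}}\label{s:final}

\subsection{Proof of Theorem \ref{T1}}
By Proposition \ref{Pst}, the forcing $\eta f_\eps$ with the constants $\eta^2g_\mu$ satisfies \eqref{N} with $\eta N$ in place of $N$. Lemma \ref{Lmod} with $\Lambda=1$ provides smooth models for \eqref{ren}, of a common scale $\rho$ with $\rho^{-1}\lesssim(1+\eta N)^{1/\alpha}$. They converge as $\eps\downarrow0$, to a limit that does not depend on $\varphi$.

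Theorem \ref{Tglob} gives \eqref{m1}, \eqref{m2}, the uniform convergence and the characterization of the limit. The convergence in $C^\alpha$ follows by interpolation, using \eqref{G2} for an exponent in $(\alpha,\alpha')$. \qed

\subsection{Proof of Theorem \ref{T2}}
We argue by contradiction, and deterministically. Suppose there are data satisfying \eqref{ell} and \eqref{N} with $N_n\to0$, constants $c_n$, and periodic solutions of
\[
\partial_tu_n=a_n(u_n)\partial_x^2u_n+F_n(z,u_n)+c_n
\]
with $[u_n]_\alpha>\delta$. We translate in time and in $u$, so that $\min u_n=0$ is attained at $t=1$. Passing to a subsequence, $a_n\to a$ locally uniformly.

\step{1} Adding a constant. Let $U$ be a smooth model of scale $\rho$ with right hand side $F$, and let $|c|\le\rho^{-2}$. We claim that $U_z+c(\cdot-z)_t$ is a smooth model of scale $\gtrsim\rho$ with right hand side $F+c$. Indeed, we add $c(z'-z)_t$ to the first component of $\mathsf T$. By (M1), this changes $E$ by a term whose size and Lipschitz constant are $\lesssim\theta(r)|c|r^2\le\theta(r)(r/\rho)^\gamma$.

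The models of Lemma \ref{Lmod} satisfy $W^n\to0$, by \eqref{size}. So Theorem \ref{Tglob} has the following consequence. For constants $c_n'\to c$ in $[-1,1]$ and a fixed smooth periodic datum, the solutions with right hand side $F_n+c_n'$ converge locally uniformly to the classical solution of $\partial_tu=a(u)\partial_x^2u+c$.

\step{2} We claim that $c_n\to0$. Suppose that $c_n\ge c\in(0,1]$ along a subsequence. Then $u_n$ lies above the solution with right hand side $F_n+c$ and datum $0$. That solution tends to $ct$, which contradicts $\min u_n(1,\cdot)=0$. The case $c_n\le-c$ is excluded in the same way, using the maximum.

\step{3} We claim that $\osc u_n\to0$. We use a local form of the comparison principle. If two solutions with bounded Hessians satisfy $u>\tilde u$ at some point of positive time $t_*$, then a path in $\{u>\tilde u\}\cap\{0\le t\le t_*\}$ joins this point to $\{t=0\}$. Otherwise, for large $K$, the function $e^{-Kt}(u-\tilde u)$ would attain a positive maximum at a positive time in the connected component of that point, taken on the torus. This is impossible by (F2).

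Suppose that $\max u_n\ge3\delta_*>0$ along a subsequence. Let $\overline u_n$ solve the same equation as $u_n$, with datum $2\delta_*$. By Steps 1 and 2, $\overline u_n\to2\delta_*$ on $[0,2]\times\R$. The maximum of $u_n$ is attained at a time in $[1,2]$. So for large $n$ there is a path $P$ in $\{u_n>\overline u_n\}\cap([0,1]\times\R)$ from $t=0$ to $t=1$. After a translation in $x$, it runs from $(0,0)$ to some $(1,x_n)$.

Let $\phi\not\equiv0$ be smooth and $3$-periodic, with $0\le\phi\le\delta_*$ and $\phi=0$ on $[0,1]$. Let $\underline u_n$ solve the same equation with datum $\phi$. By Step 1 and the strong maximum principle for the limit, we have for large $n$
\[
\underline u_n<\overline u_n\quad\text{on }[0,1]\times\R,\qquad\underline u_n(1,\cdot)>0.
\]
Choose $x_*\in[x_n,x_n+1]$ with $u_n(1,x_*)=0$. A path in $\{u_n<\underline u_n\}$ joins $(1,x_*)$ to $\{t=0\}$. It cannot meet $P$ or $P+(0,1)$, since $u_n>\overline u_n$ on both. Disjoint paths across a strip preserve the order of their end points, so it ends in $\{0\}\times[0,1]$. But there $u_n\ge0=\underline u_n$, a contradiction.

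\step{4} Conclusion. Fix a large $\Lambda$. By Lemma \ref{Lmod} and Steps 1 and 2, for large $n$ the function $u_n$ is a solution for a model of scale $\gtrsim\Lambda$. Proposition \ref{P1} with $R=1$ gives $[u_n]_\alpha\lesssim\osc u_n+\Lambda^{-\alpha}$. By Step 3 this contradicts $[u_n]_\alpha>\delta$. \qed

\subsection{Proof of Theorem \ref{T3}}
We first recall what the assumptions of \cite{OSSW} provide for base points in $B_{1/2}$, where their boundary weights are of order one. One is given formal power series
\[
\Pi_z(y)=\zz_x\cdot(y-z)_x+\sum_{\mathfrak b}\Pi_{z\mathfrak b}(y;\zz_0)\zz^{\mathfrak b},\qquad\pi_{z'z}=\sum_{|\mathfrak b|>1}\pi_{z'z\mathfrak b}(\zz_0)\zz^{\mathfrak b}
\]
in variables $\zz_x\in\R^d$ and $\zz_1,\zz_2,\dots$. The coefficients are smooth in $y$ and analytic in $\zz_0$ near $[\lambda,\lambda^{-1}]$. A multi-index $\mathfrak b$ has
\[
m(\mathfrak b):=1+\sum_{i\ge1}i\,\mathfrak b(i)-|\mathfrak b_x|
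\]
noises, with $m(\mathfrak b)\ge1$ in the sums above, and homogeneity $|\mathfrak b|:=\alpha m(\mathfrak b)+|\mathfrak b_x|$. For the components with $|\mathfrak b|<2$ the following holds.
\begin{itemize}
\item[(a)] $|\Pi_{z\mathfrak b}(y)|\lesssim[\Pi]\,|y-z|^{|\mathfrak b|}$ and $|\pi_{z'z\mathfrak b}|\lesssim[\Pi]\,|z'-z|^{|\mathfrak b|-1}$, uniformly for $\zz_0$ in a complex neighbourhood of $[\lambda,\lambda^{-1}]$.
\item[(b)] $\Gamma_{z'z}\Pi_{z'}=\Pi_z-\Pi_z(z')$. Here $\Gamma_{z'z}$ is the substitution
\[
\zz_x\mapsto\zz_x+\pi_{z'z},\qquad\zz_i\mapsto\sum_{l\ge0}\tbinom{i+l}{i}\Pi_z(z')^l\zz_{i+l}\quad(i\ge0),
\]
which acts on functions of $\zz_0$ by Taylor expansion.
\item[(c)] $((\partial_t-\zz_0\Delta)\Pi_z)(z)=\xi(z)-q$ for a series $q$ not involving $\zz_x$. The counterterm $h(k)$ is the part of $q$ with $|\mathfrak b|<2$, evaluated at $\zz_i=a^{(i)}(k)/i!$.
\end{itemize}

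We define $U_z^\vartheta-k$ and the increment of $p$ in $\mathsf T^\vartheta$ as follows. We truncate $\vartheta\Pi_z$ and $\vartheta\pi_{z'z}$ at $|\mathfrak b|<2$, and evaluate them at
\[
\zz_x=p/\vartheta,\qquad\zz_i=\vartheta^ia^{(i)}(k)/i!\quad(i\ge0).
\]
The $\mathfrak b$-component then has degree $m(\mathfrak b)$ in $\vartheta$ and degree $|\mathfrak b_x|$ in $p$. By (a) and Cauchy's estimates, \eqref{gb} holds with $\rho=c(1+[\Pi])^{-1/\alpha}$.

Under this evaluation, the substitution in (b) is the Taylor expansion of the replacement $j\mapsto\mathsf T^\vartheta j$. It does not lower homogeneities, so the truncation has no effect on the components with $|\mathfrak b|<2$. Thus (b) is the remaining hypothesis of Lemma \ref{Lgrad}, and $U^1$ is a model on $B_{1/2}$ of scale $\gtrsim\rho$.

By (c), this model is smooth with right hand side $\xi-h$. The required uniformity in the base point follows from (b), by re-expansion around a fixed point. We now apply Theorem \ref{Tint} with $R\sim\rho$ around every point of $B_{1/4}$, and bound increments over larger distances by $\osc_{B_1}u$. \qed

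\appendix
\section{Two auxiliary lemmas}

\begin{lemma}\label{LS}
Let $b\in\mathfrak A$. Let $w_z$, $z\in Q_{1/2}(z_0)$, be continuous functions such that for all $s\le r\le\frac12$ and $z\in Q_r(z_0)$
\[
\|w_z\|_{Q_s(z)}\le As^\gamma,\qquad\|w_{z_0}-w_z\|^*_{Q_r(z)}\le Br^\gamma,\qquad|(L_bw_z)_s(z)|\le Bs^{\gamma-2}.
\]
Then for every $\tau\in(0,\frac14]$
\[
\sup_{r\le1/2}r^{-\gamma}\|w_{z_0}\|_{Q_r(z_0)}\lesssim K:=\tau^{2-\gamma}A+\tau^{-6}\big(B+\|w_{z_0}\|^*_{Q_{1/2}(z_0)}\big).
\]
\end{lemma}

\begin{proof}
Write $w:=w_{z_0}$ and $Q_r:=Q_r(z_0)$, and let $s:=\tau^2r$. At each $z\in Q_r$ we split $w=w_z+(w-w_z)$ and use \eqref{moll}. Denoting by $w_s$ the mollification of $w$, we obtain
\[
\|w-w_s\|_{Q_r}\lesssim(\tau^{2\gamma}A+B)r^\gamma,\qquad r^2\|L_bw_s\|_{Q_r}\lesssim\tau^{-4}Br^\gamma.
\]
We split $w_s$ into a function vanishing on the parabolic boundary of $Q_r$ and a solution of the homogeneous equation. The maximum principle for the former and interior estimates for the latter give
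\[
\|w_s\|^*_{Q_{\tau r}}\lesssim\tau^2\|w_s\|^*_{Q_r}+r^2\|L_bw_s\|_{Q_r}.
\]
Since $\gamma>1$, these estimates combine to $\|w\|^*_{Q_{\tau r}}\lesssim(\tau^2A+\tau^{-4}B)r^\gamma$. Hence $\|w\|_{Q_r}^*\lesssim Kr^\gamma$ for $r\le\tau/2$. For $\tau/2\le r\le\frac12$ the same bound holds by the definition of $K$.

The optimal affine functions for the radii $r$ and $r/2$ differ by $\lesssim Kr^\gamma$ on $Q_r$. As $\gamma>1$, they converge to an affine $l$ with $\|w-l\|_{Q_r}\lesssim Kr^\gamma$. Finally $l=0$, because $\|w\|_{Q_r}=o(r)$.
\end{proof}

\begin{lemma}\label{LD}
Consider a solution on $Q_R(z_0)$, or the difference of two solutions. Let $\delta>0$ and $\Gamma\ge4$. Suppose that, whenever $Q_{\Gamma\ell}(z)\subset Q_{3R/4}(z_0)$, $(\delta,\ell)$-regularity on $Q_{\Gamma\ell}(z)$ implies $(\delta,4\ell)$-regularity at $z$. Then $(\delta,R/(4\Gamma))$-regularity holds on $Q_{R/2}(z_0)$.
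\end{lemma}

\begin{proof}
Let $D(z)$ be the largest radius with $Q_{D(z)}(z)\subset Q_{3R/4}(z_0)$. Call $K$ admissible if $(\delta,D(z)/K)$-regularity holds at every $z$ with $D(z)>0$. By Definition \ref{Dsol}, all large $K$ are admissible.

Let $K\ge\Gamma$ be admissible, and set $\ell:=D(z)/(2K)$. On $Q_{\Gamma\ell}(z)\subset Q_{D(z)/2}(z)$ we have $D\ge D(z)/2$, so that $(\delta,\ell)$-regularity holds there. The hypothesis gives $(\delta,2D(z)/K)$-regularity at $z$. Thus $K/2$ is admissible. By iteration $\Gamma$ is admissible, and it remains to note that $D\ge R/4$ on $Q_{R/2}(z_0)$.
\end{proof}

\end{document}
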